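\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{uthm}{Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\V{\mathcal V}
\def\D{\mathcal D}
\def\g{\mathfrak g}
\def\h{\mathfrak h}

\title{Rigid Artinian algebras of socle degree three:\\
Components of $\Hilb^d(\mathbb A^r)$ without moduli}
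\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A commutative algebra $A$ is rigid if $T^1(A)=0$, that is, if all its
infinitesimal deformations are trivial. Whether an Artinian local algebra
other than the ground field can be rigid is a long-standing question. We
construct one, defined over $\Q$, which is standard graded and level of
socle degree three (Theorem \ref{main}). It gives an elementary, generically
smooth component of a Hilbert scheme of points whose general members are all
isomorphic (Corollary \ref{hilb}).

The dual generators of the algebra are sums of trilinear forms, each having
some variables of its own. The proofs use Macaulay duality, semicontinuity,
and ruler constructions in a projective space of tensors.
\end{abstract}

\section{Introduction}

Let $K$ be an algebraically closed field of characteristic zero, and let
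$A=R/I$ be an Artinian local quotient of $R=K[x_1,\ldots,x_r]$. The first
order deformations of $A$ as a commutative algebra are classified by
\begin{equation*}
T^1(A)=\operatorname{coker}\bigl(\Der_K(R,A)\to\Hom_R(I,A)\bigr),
\end{equation*}
and $A$ is called \emph{rigid} when this space is zero. Rigid singularities
of higher dimension are well known: M.~Schlessinger showed that isolated
quotient singularities of dimension at least three are rigid \cite{Sc}. In
dimension zero no example other than $A=K$ has been known. We refer to
\cite{Ha} for the deformation theory, and to \cite{J3} for a survey of the
surrounding problems.

A rigid local algebra $A\ne K$ cannot be smoothable. This excludes $r\le2$,
by J.~Fogarty's theorem \cite{Fo}. When $r=3$ nonsmoothable algebras exist
\cite{I}, but they have length at least twelve \cite{DJNT}.

When $r\ge4$, many components of the Hilbert scheme $\Hilb^d(\mathbb A^r)$
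are known to be \emph{elementary}: they parametrize only local algebras.
A.~Iarrobino and J.~Emsalem found the first, of Hilbert function $(1,4,3)$,
by a tangent space calculation \cite{IE}. Others are due to
I.~R.~Shafarevich, J.~Jelisiejew, and M.~Satriano and A.~Staal
\cite{Sh,J1,SS}, and the components with $d\le10$ are classified in
\cite{GKS}. The method of \cite{IE,Sh,J1} is to show that $T^1(A)$ vanishes
in negative degrees. The algebras so obtained still deform in nonnegative
degree; those of Hilbert function $(1,4,3)$ have six moduli. This leaves two
questions.
\smallskip\par
$\bullet$ Is there a rigid Artinian local algebra other than $K$?
\smallskip\par
$\bullet$ Can the general members of an elementary component of
$\Hilb^d(\mathbb A^r)$, $d>1$, all be isomorphic?
\smallskip\par
We answer both affirmatively.

\begin{uthm}(Theorem \ref{main}) There is a standard graded Artinian level
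algebra $A$ over $\Q$, of socle degree three, with $T^1(A)=0$.
\end{uthm}

\begin{uthm}(Corollary \ref{hilb}) Over every field of characteristic zero,
or of large enough characteristic, there are infinitely many rigid Artinian
local algebras. For suitable $r$ and $d>1$, the scheme
$\Hilb^d(\mathbb A^r_K)$ has an elementary component in which the subschemes
isomorphic to a single $\Spec A$ form a smooth dense open set.
\end{uthm}

A related use of dual generators is that of A.~Iarrobino and H.~Srinivasan
\cite[Theorems 3.7, 3.11, 4.6]{IS}. They show that the quadrics
$\langle wx,wy,wz\rangle$, with their extra linear relations, force a dual
generator to split as $G+\alpha W^{[j]}$. They use the splitting to calculate
the tangent space one piece at a time, and so identify a component. In their
family the coefficient $\alpha$ is not a modulus of the algebra, since $W$
occurs in only one summand; the moduli all come from $G$. Deformations of
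such sums have recently been studied also by P.~Oszer \cite{O}.

We take a vector valued cubic $F$ in which \emph{every} summand has variables
of its own, and shares its remaining variables with other summands. Linear
relations among the partial derivatives of $F$ force its deformations to
split into pieces (Section \ref{systems}). The private variables absorb the
coefficients of the summands, while the shared variables impose collinearity
conditions on them. We arrange that these conditions leave no freedom
(Section \ref{algebra}). That step uses von Staudt's ruler constructions, as
does the universality theorem of N.~Mn\"ev \cite{Mn}. The related
``Murphy's law'' theorems of R.~Vakil and Jelisiejew \cite{V,J2} describe
deformation spaces only up to smooth factors or retraction, so they do not
yield rigidity.

\section{Notation and basic results}

We work over $\C$; the choices defining $A$ will be made over $\Q$. A
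\emph{general} point of an irreducible variety is one in a suitable dense
open subset. We often use semicontinuity in the following form: the points
where a three term complex of vector bundles is exact in the middle form an
open set.

Let $\V$ and $T$ be finite dimensional vector spaces. The ring
$R=\Sym\V^*$ acts on $\D=\Sym\V$, and hence on $T\otimes\D$, by
differentiation, written $\circ$. Let $F\in T\otimes\D_3$, $I=\Ann F$, and
$A=R/I\cong R\circ F$. By Macaulay duality \cite{IK}, the inverse system
$I^\perp\subset\D$ is generated by the cubics $\tau(F)$, $\tau\in T^*$. Each
$\xi\in T^*\otimes R_1$ defines an $R$-linear map
$T\otimes\D\to\D$, $G\mapsto\xi\circ G$.

\begin{lemma}\label{dual}
Let $\varphi\in\Hom_R(I,A)$ be homogeneous of degree $\nu$.
\begin{enumerate}[i.]
\item There is $G\in T\otimes\D_{3-\nu}$ with $f\circ G=\varphi(f)\circ F$
for all $f\in I$.
\item If $\xi\circ F=0$, then $\xi\circ G\in I^\perp$.
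\item If $G\in\V\cdot(R\circ F)+\End(T)F$, then $\varphi$ is zero in
$T^1(A)$. We call such $G$ \emph{trivial}.
\end{enumerate}
\end{lemma}
\begin{proof}
The graded module $T\otimes\D$ is injective, so $I\to A\cong R\circ F$
extends to a map $R\to T\otimes\D$. This gives (i). For (ii), we have
$f\circ(\xi\circ G)=\varphi(f)\circ(\xi\circ F)=0$ when $f\in I$. For (iii),
$I$ kills $\End(T)F$; and if $X_i$ is the basis of $\V$ dual to the
variables $x_i$, then
$f\circ(X_i(a\circ F))=(a\,\partial f/\partial x_i)\circ F$ for $f\in I$ and
$a\in R$.
\end{proof}

\begin{definition}
A \emph{system} on a vector space $Z$ is a subspace $B\subset T\otimes Z$.
Its \emph{density} is $\dim B/\dim(T\otimes Z)$. The \emph{slices} at $Z_i$
of a tensor $G\in T\otimes Z_1\otimes\cdots\otimes Z_n$ are the elements of
$T\otimes Z_i$ obtained by applying linear functionals on
$\bigotimes_{l\ne i}Z_l$. We say that $G$ \emph{satisfies} a system $B$ on
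$Z_i$ if these slices lie in $B$. It satisfies $B$ \emph{modulo} a subspace
$M\subset\bigotimes_{l\ne i}Z_l$ if this holds for the functionals vanishing
on $M$. A \emph{solution} of $(B_1,\ldots,B_n)$ is a tensor satisfying $B_i$
at $Z_i$ for every $i$.
\end{definition}

\begin{lemma}\label{free}
Let $\dim T$ be large. Let $B_i$ be general systems on spaces $Z_i$ of
dimensions divisible by $12$, any two being either the same or chosen
independently.
\begin{enumerate}[i.]
\item If the densities are at most $0.45$, then $(B_1,B_2)$ has no nonzero
solution.
\item If they are at most $0.6$, then $(B_1,B_2,B_3)$ has no nonzero
solution.
\item If they are at least $0.55$, then
$B_1\otimes Z_2+B_2\otimes Z_1=T\otimes Z_1\otimes Z_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (iii) is (i) for the annihilators of the $B_i$. For (i) and (ii) we
specialize each $B_i$ into $B\otimes\C^{m_i}$. So it suffices to treat
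$n=2$ or $3$ copies of one general system $B$ on $Z=\C^{12}$, of density
$\rho\le0.455$ or $\rho\le0.605$ respectively.

Let $H=(Z^{\otimes(n-1)})^{\oplus n}$. Identify $H\otimes Z$ with
$(Z^{\otimes n})^{\oplus n}$ by moving the last factor to position $i$ in the
$i$-th summand, and let $\Delta\subset H\otimes Z$ be the diagonal. We claim
that for every subspace $H_0\subset H$,
\begin{equation}\label{trace}
\dim\bigl(\Delta\cap(H_0\otimes Z)\bigr)\le\frac{11+n}{n}\dim H_0 .
\end{equation}
Choose a Hermitian product on $Z$. The orthogonal projection $P_\Delta$ is an
$n\times n$ block matrix whose blocks are $1/n$ times permutations of the
tensor factors. The diagonal ones are the identity, and the others move the
last factor. So the partial trace of $P_\Delta$ over $Z$ has diagonal blocks
$12/n$ and other blocks of norm $1/n$, and its norm is at most $(11+n)/n$.
The left side of \eqref{trace} is at most
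$\operatorname{tr}(P_\Delta(P_{H_0}\otimes1))$, which proves the claim.

Now let $0\ne G\in T\otimes Z^{\otimes n}$, and let $S\subset T\otimes Z$ be
the span of its slices at all $n$ positions, of dimension
$v\le n12^{n-1}$. A basis of $S$ is an element
$\lambda\in T\otimes\C^v\otimes Z$. Expressing the slices in this basis gives
an injection $\beta:\C^v\to H$ that carries $\lambda$ into
$T\otimes\Delta$. The number of parameters for $\beta$ is bounded
independently of $t=\dim T$. By \eqref{trace}, the spaces $S$ that arise form
a family of dimension at most $tv(11+n)/n+O(1)$. The condition $S\subset B$
has codimension $12tv(1-\rho)$. Since $12(1-\rho)>(11+n)/n$, a general $B$
contains no such $S$.
\end{proof}

The densities allowed in (ii) and (iii) overlap. We will use density about
$0.55$, so that (iii) controls $T^1$ in degree one and (ii) is available in
degree zero.

\section{Systems having prescribed solutions}\label{systems}

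In Section \ref{sub1} we study the tensors satisfying two general systems,
and the linear maps that respect them (Lemma \ref{WB}). In Section
\ref{sub2} we show that systems chosen to have a few given solutions have no
unexpected ones (Proposition \ref{generic}).

From now on $\dim Y=12$ and $\dim T=\dim U=\dim U'=t$, a large multiple of
$240$. We let $E\subset T\otimes Y$ be a system of density $0.55$, and put
\begin{equation*}
X=E\otimes U\otimes U'\ \subset\ \widehat X=T\otimes Y\otimes U\otimes U'.
\end{equation*}
The slices of $p\in\widehat X$ at $U$ are its \emph{rows} $p(\eta)$,
$\eta\in Y^*\otimes U'^*$. Those at $U'$ are its \emph{columns}. For a
subspace $\Sigma\subset X$ we write $\row\Sigma$ and $\col\Sigma$ for the
spans of the rows and columns of its elements, and $M(\Sigma)$ for the
smallest subspace of $U\otimes U'$ with $\Sigma\subset E\otimes M(\Sigma)$.
We call $\Sigma$ \emph{free} if these three spaces have the largest possible
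dimensions, $12t\dim\Sigma$, $12t\dim\Sigma$ and $\dim E\cdot\dim\Sigma$.
Inside $\End(Y\otimes U\otimes U')$ we set
\begin{equation*}
\h=\End Y+\End U',\qquad\h'=\End Y+\End U,\qquad\g=\h+\h' ,
\end{equation*}
so $\h\cap\h'=\End Y$. Each statement below has a mirror image, in which $U$
and $U'$ are exchanged. We use these without comment.

\subsection{The spaces $W_B$}\label{sub1}

For a system $B$ on $U$, let $W_B$ be the space of $p\in X$ satisfying $B$.
A linear map $D:X\to\widehat X$ is \emph{compatible} with $B$ if $p\in W_B$
and $p(\eta)=0$ imply $(Dp)(\eta)\in B$. Let
$n_0=\dim\Hom(X,\widehat X)$.

\begin{lemma}\label{WB}
Let $E$ be general, and consider systems $B$ of density $0.55$.
\begin{enumerate}[i.]
\item If $\alpha\in\End Y$ preserves $E$, or agrees on $E$ with an element
of $\End T$, then $\alpha$ is a scalar.
\item The spaces $W_B$ form a vector bundle over the general pairs $(E,B)$.
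For such a pair $\row W_B=B$, and the rows of $200$ general elements of
$W_B$ are linearly independent.
\item A map $D$ compatible with $n_0$ general systems on $U$, and with $n_0$
general systems on $U'$, is the restriction of an element of $\End T+\g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix bases $y_i$ of $Y^*$ and $z_l$ of $U'^*$. Let $Y_0\subset Y$ be the
kernel of one or two of the functionals $y_i$, $y_i+y_{i'}$. Then
$E\to T\otimes Y/Y_0$ is onto, and its kernel is a general subspace of
$T\otimes Y_0$ of dimension at least $4t$. So a bounded number of general
elements of this kernel have rank $\dim Y_0$ and independent images in $T$.

We first show (i). If $\alpha$ agrees on $E$ with an element of $\End T$,
then $\varepsilon(y)=0$ implies $\varepsilon(\alpha^*y)=0$ for
$\varepsilon\in E$. Hence all $y_i$ and $y_i+y_{i'}$ are eigenvectors of
$\alpha^*$, and $\alpha$ is a scalar. For the other assertion, write
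$T=\bigoplus_{i=1}^{13}\C\tau_i\oplus T'$, and specialize $E$ to the sum of a
subspace of $T'\otimes Y$ and lines $\C\tau_i\otimes v_i$, where the $v_i$
are a projective frame of $Y$.

For (ii) take $B=T_2\otimes U$ with $\dim T_2=0.55t$. Then $E$ meets
$T_2\otimes Y$ transversally, in a general subspace $E_0$ of dimension
$1.2t$. So the spaces $W_B$ form a bundle near this point, where
$W_B=E_0\otimes U\otimes U'$. Each of $y_i$, $y_i+y_{i'}$ maps $E_0$ onto
$T_2$, so $\row W_B=B$. Elements $\varepsilon\otimes m$, with $m$ invertible
and $\varepsilon\in E_0$ general, give the independence.

We now show (iii). Call $\eta$ \emph{simple} if it is a basis tensor
$y_i\otimes z_l$, or the sum of two distinct ones having a common factor.
Let $\Xi=\Xi_1\otimes\Xi_2$ be spanned by one simple tensor, or by two basis
tensors having a common factor. The map $X\to\Hom(\Xi,T\otimes U)$ is onto.
Its kernel $X(\Xi)$ contains tensors $p$ for which $\eta\mapsto p(\eta)$ has
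kernel exactly $\Xi$. Indeed, take
$p=\varepsilon\otimes m+\varepsilon'\otimes m'$, where $m+m'$ is invertible,
$m$ kills $\Xi_2$, $m'$ kills a complement of $\Xi_2$, and
$\varepsilon,\varepsilon'\in E$ are general subject to
$\varepsilon'(\Xi_1)=0$. Two general elements of $X(\Xi)$ likewise have
independent row spaces.

Fix a simple $\eta$. When $B=T_2\otimes U$, the map $W_B\to B$,
$p\mapsto p(\eta)$, is onto, and the construction just given works inside
$W_B$. So for general $B$ also, $W_B\cap X(\eta)$ contains some $p$ with
$\dim\row p=12t-1$. Thus the irreducible variety of pairs $(p,B)$, with
$p\in X(\eta)$ of this rank and $B\supset\row p$, dominates the Grassmannian
of systems.

Suppose that $D$ is compatible with a general $B$. Then for general
$p\in X(\eta)$, the vector $(Dp)(\eta)$ lies in the general $B$ containing
$\row p$, hence in $\row p$. Write $(Dp)(\eta)=p(\zeta)$. Comparing $p$, $p'$
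and $p+p'$ for a general pair shows that $\zeta$ is independent of $p$,
modulo $\eta$. It follows that for all $p\in X$,
\begin{equation*}
(Dp)(\eta)=g_\eta(p(\eta))+p(\zeta_\eta),\qquad g_\eta\in\End(T\otimes U).
\end{equation*}
For basis tensors $\eta,\eta'$ having a common factor, additivity gives
\begin{equation*}
(g_{\eta+\eta'}-g_\eta)p(\eta)+(g_{\eta+\eta'}-g_{\eta'})p(\eta')
+p(\zeta)=0
\end{equation*}
for some $\zeta$. Taking $p\in X(\langle\eta,\eta'\rangle)$ shows that
$\zeta\in\langle\eta,\eta'\rangle$. As $p(\eta)$ and $p(\eta')$ are
arbitrary, $g_\eta-g_{\eta'}$ is a scalar. Hence $D$ is the restriction of an
element of $\End(T\otimes U)+\End(Y\otimes U')$.

The maps compatible with given systems form a vector space. While it
contains a map not of this form, one more general system lowers its
dimension. So a map $D$ as in (iii) has this form, and also the mirror form.
Decompose $D\in\Hom(E,T\otimes Y)\otimes\End U\otimes\End U'$ into scalar and
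traceless parts in the last two factors. The part traceless in both is zero.
The coefficients of the parts traceless in just one are induced both by
$\End T$ and by $\End Y$, so are scalars by (i). The remaining part is
induced by $\End T+\End Y$. This completes the proof.
\end{proof}

\subsection{Systems containing the slices of a few tensors}\label{sub2}

Let $J,J'$ be disjoint sets of $n_0$ indices each. Consider a subspace
$\Sigma\subset X$ of dimension $s\le200$, systems $C_j\supset\row\Sigma$ on
$U$ for $j\in J$, and systems $C_j\supset\col\Sigma$ on $U'$ for $j\in J'$,
of any prescribed dimensions at most $0.55t^2+2400t$. Put $M=M(\Sigma)$ and
$X^+=X+T\otimes Y\otimes M$.

\begin{proposition}\label{generic}
For general $(E,\Sigma,(C_j))$ the following statements, and their mirror
images, hold. Here $i\ne i'$ are in $J$, and $j\ne j'$ are in $J'$.
\begin{enumerate}[i.]
\item $\Sigma$ is free, and $\g\otimes\Sigma\to\widehat X$ is injective.
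\item Let $e_1,e_2,e_3,e_4\in X^+$ have sum zero and satisfy
$C_i,C_{i'},C_j,C_{j'}$ respectively. Then $e_1,e_2\in\h\Sigma$ and
$e_3,e_4\in\h'\Sigma$.
\item Let $(Z,C)$ be $(Y,E)$, or $(U,C_l)$ with $l\in J\setminus\{i,i'\}$.
Let $G_1,G_2\in E\otimes U\otimes Z$ satisfy $C_i,C_{i'}$ respectively at
$U$, and let $G_1-G_2$ satisfy $C$ at $Z$. Then
$G_1=G_2\in\Hom(U',Z)\Sigma$. Also, $(E,C_i,C_i)$ has no nonzero solution.
\item No triple of the systems $C_l$, $l\in J\cup J'$, with repetitions
allowed, has a nonzero solution.
\item Let $Z_1=Z_3=U$, $Z_2=U'$, and $l\in J$. Suppose that
$G\in T\otimes Z_1\otimes Z_2\otimes Z_3$ satisfies $C_j$ at $Z_2$, and
satisfies $C_i$ at $Z_1$ and $C_l$ at $Z_3$ modulo $M$. Then
\begin{equation*}
G\in\Hom(Y,Z_3)\Sigma+\Hom(Y,Z_1)\Sigma,
\end{equation*}
where $U\otimes U'$ is read as $Z_1\otimes Z_2$ in the first summand and as
$Z_3\otimes Z_2$ in the second.
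\end{enumerate}
\end{proposition}
\begin{proof}
We prove the stronger statements in which $M\supset M(\Sigma)$ has dimension
$200\dim E=1320t$. Take as parameters $E$, $M$, tensors
$p_1,\ldots,p_s\in E\otimes M$ having independent rows and independent
columns, and the $C_j$. They form an irreducible variety dominating the
original one, and at its general point
$\Sigma=\langle p_1,\ldots,p_s\rangle$ is free. Each remaining statement
follows from the exactness of a complex of vector bundles, whose first map
parametrizes the asserted solutions and whose second map imposes the
conditions. In (ii) the first term consists of the quadruples in
$(\h\otimes\C^s)^2\oplus(\h'\otimes\C^s)^2$ with sum zero. So it suffices to
check each statement at one point.

We use \emph{split} points. Let $\pi\in\C^L\otimes M$, with $L=6$ or $3$, be
an $L$-tuple of matrices having independent rows and independent columns.
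Write $1_Y\in Y^*\otimes Y$ for the identity and $v_1,\ldots,v_s$ for the
basis of $\C^s$, and set
\begin{gather*}
T=T_0\oplus T',\qquad T_0=\C^s\otimes Y^*\otimes\C^L,\qquad
p_k=v_k\otimes1_Y\otimes\pi,\\
E=(\C^s\otimes1_Y\otimes\C^L)\oplus E',\qquad
C_l=\row\Sigma\oplus C'_l\quad\text{or}\quad\col\Sigma\oplus C'_l .
\end{gather*}
Here $E'$ and the $C'_l$ are systems over $T'$, of density at most $0.551$
since $t$ is large. All the conditions split into a part over $T_0$ and a
part over $T'$. We must find only the asserted solutions over $T_0$, and only
zero over $T'$. The split points form an irreducible family, so the two parts
may be checked at different points. Over $T'$ only $M,E'$ and the $C'_l$
matter, and we may enlarge the systems.

{\bf Parts (i)--(iii) over $T_0$.} Identify $U$ and $U'$ with
$\C^3\otimes\C^{t/3}$. Let $\omega_1,\omega_2,\omega_3$ be the standard basis
of the space $\mathfrak{so}_3$ of skew matrices, and let $m,m'$ generate the
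algebra $\End\C^{t/3}$. Take
\begin{gather*}
\pi=(\omega_1\otimes1,\ \omega_2\otimes1,\ \omega_3\otimes1,\ 1,\
1\otimes m,\ 1\otimes m'),\\
M\subset\mathfrak{so}_3\otimes1+1\otimes\End\C^{t/3}.
\end{gather*}
For $t\times t$ matrices $\lambda,\mu$ we have three facts.
\begin{enumerate}[a.]
\item If $\pi\lambda$ or $\lambda\pi$ lies in $\C^6\otimes M$, then $\lambda$
is a scalar. For the entry $1$ gives $\lambda=\omega\otimes1+1\otimes c$. The
first three entries then show that $c$ and $\omega^2$ are scalars, and the
latter forces $\omega=0$.
\item If $\pi\lambda=\mu\pi$, then $\lambda=\mu$ commutes with all entries of
$\pi$, so is a scalar.
\item If $\pi\lambda=\mu\pi^{\mathrm t}$, with each entry transposed, then
$\lambda=0$. For $\lambda=\mu$ anticommutes with $\mathfrak{so}_3\otimes1$,
so it also commutes with
$[\mathfrak{so}_3,\mathfrak{so}_3]\otimes1=\mathfrak{so}_3\otimes1$.
\end{enumerate}
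Fact (b) gives the injectivity in (i). A tensor in
$T_0\otimes Y\otimes U\otimes Z$ satisfying $\row\Sigma$ is a sum of terms
$v_k\otimes\alpha\otimes\pi\lambda$, with $\alpha$ running over a basis of
$\End Y$ that contains $1_Y$. If $Z=U'$ and the tensor lies in $X^+$, then
$\lambda$ is a scalar whenever $\alpha\ne1_Y$, by (a). This gives (ii). In
(iii) only $\alpha=1_Y$ occurs, so $G_1,G_2\in\Hom(U',Z)\Sigma$. An element of
this space that satisfies $\row\Sigma$ at $Z=U$ is zero by (c). One that
satisfies $E$ at $Z=Y$ is zero because the components of its slices in
$Y^*\otimes Z$ have rank at most one, and must be multiples of $1_Y$. This
gives both assertions of (iii).

{\bf Part (ii) over $T'$.} Write $U=U'=\bigoplus_{x=1}^{20}U_x$, each $U_x$
being a copy of a space $U_0$. Take $M=1_{20}\otimes M_0$: its elements are
block diagonal, with twenty equal blocks from $M_0\subset\End U_0$. Fix a
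basis of $T'$, let $T_1$ be spanned by the fraction $0.56$ of it, and let
$E'=T_1\otimes Y$. (Rounding is harmless, as $t$ is large.) Give each basis
vector $\tau\in T_1$ to just one of the four systems, which is to contain
$\tau\otimes U$. For every other basis vector $\tau$ choose an index
$x(\tau)$, and let all four systems contain $\tau\otimes U_x$ for
$x\ne x(\tau)$. We can give each system density
$0.14+0.44\cdot\frac{19}{20}=0.558$. For $\tau\in T_1$ at most one $e_k$ has
a nonzero $\tau$-component, so none has. For the other $\tau$, the
$\tau$-component of $e_k$ lies in $Y\otimes M$ and has a zero diagonal block,
so is zero.

{\bf Part (iii) over $T'$.} When $Z=U$, take the same $E'$. Give each basis
vector of $T_1$ to one of the three systems, and the others to all three;
the densities exceed $0.6$. For every $\tau$, two of $G_1,G_2,G_1-G_2$ have
zero $\tau$-component, so $G_1=G_2=0$.

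When $Z=Y$, take $E'$ general, $C'_i=T_1\otimes U$ and
$C'_{i'}=T_2\otimes U$, where $T_1,T_2,T_1+T_2$ have relative dimensions
$0.56,0.56,0.8$ in $T'$. Then $E'\cap((T_1+T_2)\otimes Y)$ is a general
system over $T_1+T_2$, of density at most $0.351/0.8<0.45$. So $G_1=G_2$, by
Lemma \ref{free}(i). This tensor is zero, as
$E'\cap((T_1\cap T_2)\otimes Y)=0$.

For $(E,C_i,C_i)$, take $E'=T_1\otimes Y$ and $C'_i$ general, and apply Lemma
\ref{free}(i) to $C'_i\cap(T_1\otimes U)$.

{\bf Parts (iv) and (v).} Write $U_0=\C^3\otimes\C^{t/60}$. Take $L=3$,
$\pi=(1_{20}\otimes\omega_k\otimes1)_k$, and $M=1_{20}\otimes M_0$ with
\begin{equation*}
\mathfrak{so}_3\otimes1\subset M_0\subset
\mathfrak{so}_3\otimes1+1\otimes\End\C^{t/60}.
\end{equation*}
Let each $C'_l$ be a direct sum of independent general systems on the $U_x$,
of density at most $0.6$. Over $T'$, (iv) follows from Lemma \ref{free}(ii).
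Over $T_0$ we may drop the factor $\C^s\otimes Y^*$. Then $\row\Sigma$ and
$\col\Sigma$ consist of the tensors skew in their two factors $\C^3$. A
solution is alternating in four factors $\C^3$, so is zero. This proves (iv).

In (v), decompose $G$ into components
$G_{xyz}\in T\otimes U_x\otimes U_y\otimes U_z$. If $y\ne x,z$, then
$G_{xyz}$ is a solution, so is zero. Now fix $z$. For $x\ne z$ the tensor
$G_{xxz}$ satisfies the systems at $Z_1$ and $Z_2$ exactly, and the system
at $Z_3$ modulo $M_0$. Also, $G_{xxz}-G_{x'x'z}$ satisfies the system at
$Z_3$ exactly.

Over $T'$, for distinct $x,x',z$, the exact conditions involve five
independent systems. Order them cyclically, as those at $(Z_1,x)$,
$(Z_1,x')$, $(Z_2,x)$, $(Z_2,x')$, $(Z_3,z)$. Split $T'$ into five equal
parts, omit each part from one consecutive pair of systems, and include it
fully in the other three. The densities are $0.6$, and over each part two of
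$G_{xxz}$, $G_{x'x'z}$ and their difference vanish. So $G_{xxz}=0$ for this
choice, and hence for general systems.

Over $T_0$, the first two conditions say that $G_{xxz}$ is the alternating
tensor $(\omega_k)_k$ times an element of $\End\C^{t/60}\otimes U_z$. By the
choice of $M_0$, the traceless part of this element gives a solution, and so
does $G_{xxz}-G_{x'x'z}$. Both are zero by (iv). Hence, subtracting an
element of $\Hom(Y,Z_3)\Sigma$, we may assume $G_{xxz}=0$ for all $x\ne z$.
Likewise we may assume $G_{zxx}=0$.

Only the components $G_{zzz}$ remain. Since no nonzero element of $M$ is
supported in one block, they are solutions, and vanish. This completes the
proof of the Proposition.
\end{proof}

\section{A rigid algebra}\label{algebra}

In Section \ref{config} we choose a finite set of tensors and define $F$. In
Section \ref{degzero} we determine the deformations of degree zero
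(Proposition \ref{zero}). We treat the other degrees in Section \ref{end}.

\subsection{The dual generators}\label{config}

We choose $E$, and systems $B_j$ of density $0.55$, on $U$ for $j\in J$ and
on $U'$ for $j\in J'$. We also choose a basis $q_{j1},q_{j2},\ldots$ of each
$W_j=W_{B_j}$, and a basis $d_1,\ldots,d_N$ of $X$. By Lemma \ref{WB}(ii),
the general such data form an irreducible variety, rational over $\Q$. Let
$Q$ be the set of all $q_{jk}$. For $q=\sum c_id_i$ put
$s_i(q)=\sum_{l\le i}c_ld_l$. We call a subspace $\Sigma\subset X$
\emph{small} if it is spanned by at most $120$ elements of $Q$, together with
at most $80$ vectors of the form $d_i$ or $s_i(q)$, where $q$ is one of those
elements. There are finitely many small subspaces. We put
$\Sigma_j=\Sigma\cap W_j$.

\begin{lemma}\label{small}
For general data, every small $\Sigma$ has the following properties, and
their mirror images. The spaces $\Sigma_j$, $j\in J\cup J'$, are
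independent; $B_j\cap\row\Sigma=\row\Sigma_j$ for $j\in J$; and Proposition
\ref{generic} holds with $C_j=B_j+\row\Sigma$ for $j\in J$ and
$C_j=B_j+\col\Sigma$ for $j\in J'$.
\end{lemma}
\begin{proof}
Fix the indices describing $\Sigma$. Let $\Sigma^0$ be the span of the
selected elements of $Q$, and $\Sigma^0_j$ the span of those from $W_j$. By
Lemma \ref{WB}(ii) we may reverse the order of choice: the selected elements
are general in $X$, and each $B_j$ is general among the systems containing
the rows, or columns, of $\Sigma^0_j$. The subgroup of $\mathrm{GL}(X)$
fixing $\Sigma^0$ pointwise acts on the bases $(d_i)$, and $\Sigma$ depends
equivariantly on the basis. So $\Sigma$ is a general subspace of its
dimension containing $\Sigma^0$, independent of the $B_j$. Hence
$B_j\cap\row\Sigma=\row\Sigma^0_j$, which gives $\Sigma_j=\Sigma^0_j$, and
$(E,\Sigma,(C_j))$ is general.
\end{proof}

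We now fix data over $\Q$ satisfying Lemmas \ref{free}, \ref{WB} and
\ref{small}, and put $d_0=d_N-d_{N-1}-d_{N-2}$. We may also assume that every
$q\in Q$ has nonzero first coordinate, and that $d_0$ and any $80$ elements
of $Q$ are independent. Dividing all $d_i$ by one integer changes no small
subspace, so we may assume that all $q\in Q$ have integer coordinates.

Let $\Pi_0$ consist of the following vectors:
\begin{itemize}
\item $d_1,\ldots,d_N$ and $d_{N-2}+d_{N-1}$;
\item for each $q\in Q$, the points of the path from $d_1+d_2$ to $q$ that
corrects the coordinates in order, by steps $\pm d_i$;
\item the sums $q_{jk}+q_{jl}$ with $k\ne l$.
\end{itemize}
Select eight indices in $J$ and eight in $J'$, which we call
\emph{principal}. Let $\mathcal Z$ be the set of the $80$ vectors
$q_{j1},\ldots,q_{j5}$ with $j$ principal. For $x\in\Pi_0$, omit at most one
element of $\mathcal Z$ so that the remaining set $\mathcal Z(x)$, together
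with $x$ and $d_0$, is independent. Define
\begin{gather*}
\Pi_1=\Bigl\{x+\sum_{z\in S}z\ \Big|\ x\in\Pi_0,\ S\subset\mathcal Z(x)\Bigr\},
\\ \Pi=\Pi_1\cup(\Pi_1+d_0)\cup\{d_0\}.
\end{gather*}

\begin{lemma}\label{Pi}
\begin{enumerate}[i.]
\item Any twelve elements of $\Pi$ lie in a small subspace.
\item $\Pi_1$ can be listed, beginning with $d_1,\ldots,d_N$, so that each
later element is $x\pm y$, where $x,y$ are earlier elements and $x,y,d_0$
are independent.
\item Let $p\in\Pi$ with $j$ principal, or let $p=q_{jk}$ with $j$ arbitrary.
At least four of $q_{j1},\ldots,q_{j5}$ are vectors $z$, independent of $p$,
for which $p+z$ or $p-z$ is in $\Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
A point on the path to $q$ lies in $\langle d_1,d_2\rangle$ or in some
$\langle s_{i-1}(q),d_i\rangle$. So twelve elements of $\Pi$ involve at most
$80+24$ elements of $Q$ and $5+24$ further vectors. This gives (i). During
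the steps $\pm d_1$ of a path the second coordinate is $1$, and during the
later steps the first coordinate is nonzero. This gives the independence in
(ii) along the paths. The rest of (ii), and (iii), follow from the
definitions.
\end{proof}

A \emph{face} is a subspace $\langle p\rangle$ with $p\in\Pi$, or a two
dimensional subspace containing three pairwise independent elements of $\Pi$.

\begin{definition}\label{defF}
A \emph{row block} is a pair $a=(\sigma_a,j)$ with index $j\in J$, where
either $\sigma_a=0$, or $\sigma_a$ is a face and $j$ is principal. It carries
a copy $Z_a$ of $U$ and the system $B_a=B_j+\row\sigma_a$, and we put
$W_a=W_{B_a}$. \emph{Column blocks} are defined in the same way from
$J'$ and $U'$.

For every row block $a$ and column block $b$, choose a rational basis of
$W_{ab}=W_a\cap W_b$. Each basis element $p$ gives a \emph{private block}
$c=(a,b,p)$, carrying a copy $Z_c$ of $Y$ and the system $B_c=E$. Let $\V$ be
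the direct sum of the spaces $Z_c$ over the blocks of all three kinds, and let
\begin{equation}\label{eF}
F=\sum_{c=(a,b,p)}p(Z_c,Z_a,Z_b)\ \in\ T\otimes\Sym^3\V ,
\end{equation}
where the summand is $p$, written in the variables of these three blocks. We
put $A=R/\Ann F$.
\end{definition}

In each argument below, $\Sigma$ is a small subspace containing the points of
$\Pi$ and the faces under discussion; Lemma \ref{Pi}(i) provides one. For a
row block $a=(\sigma_a,j)$, Lemma \ref{small} gives
\begin{equation}\label{eSa}
\Sigma_a:=\Sigma\cap W_a=\sigma_a+\Sigma_j,\qquad
B_a\cap\row\Sigma=\row\Sigma_a ,
\end{equation}
and similarly for column blocks. We put $\Sigma_c=0$ for a private block.

\begin{lemma}\label{local}
Let $a$ be a row block, $b$ a column block, and $c$ any block.
\begin{enumerate}[i.]
\item An element of $\h\Sigma$, or of $\Hom(U',Z)\Sigma$, that satisfies
$B_a$ lies in $\h\Sigma_a$, or in $\Hom(U',Z)\Sigma_a$, respectively.
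\item For $\Sigma'\subset\Sigma$, an element of $\End(Y)\Sigma$ lying in
$X+T\otimes Y\otimes M(\Sigma')$ lies in $\Sigma+\End(Y)\Sigma'$.
\item $W_{ab}\subset\Sigma$. An element of $X^+$ satisfying $B_a$ and $B_b$
lies in $\End(Y)W_{ab}$.
\item An element of $\Hom(U',Z_c)\Sigma$ satisfying $B_c$ at $Z_c$ lies in
$\Sigma_c$ if $c$ is a column block, and is zero otherwise.
\item Given an index $j_0$ and a subspace $\Sigma'\subset\Sigma$ of dimension
at most $4$, we can discard $j_0$ and at most four more indices so that the
sum of the remaining $\Sigma_j$ meets $\Sigma'+\Sigma_{j_0}$ in zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Freeness identifies $\row\Sigma$ with $\Sigma\otimes Y^*\otimes U'^*$, so (i)
follows from \eqref{eSa}. For (ii), write the element as
$\sum\alpha_kp_k$, using a basis of $\Sigma$ that extends one of $\Sigma'$.
By freeness $\alpha_kE\subset E$ when $p_k\notin\Sigma'$, and Lemma
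\ref{WB}(i) applies.

By Proposition \ref{generic}(i),(ii) and part (i), an element as in (iii)
lies in $\h\Sigma_a\cap\h'\Sigma_b=\End(Y)(\Sigma_a\cap\Sigma_b)$. If it is
in $X$, then it is in $\Sigma$ by (ii). This proves (iii), and the same
argument proves (iv) for a column block. For the other blocks use Proposition
\ref{generic}(iii) with $G_2=0$. In (v), the intersection has dimension at
most four once $j_0$ is discarded, and a suitable further index can always be
discarded to lower a positive dimension.
\end{proof}

\begin{lemma}\label{shape}
\begin{enumerate}[i.]
\item $R_2\circ F=\bigoplus_cB_c$, and $R_3\circ F=T$.
\item A triple $(B_c,B_{c'},B_{c''})$ has a nonzero solution only if the
three blocks are of three different kinds.
\end{enumerate}
\end{lemma}
\begin{proof}
Differentiating $F$ by a variable of $(a,b,p)$ and one of $b$ gives a row of
$p$, in $T\otimes Z_a$. Every element of $\Pi$ lies in some $W_b$, and
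$\row W_j=B_j$, so these rows span $B_a$. Column blocks are similar.
Differentiating by variables of $a$ and $b$ gives the sum of the $B_c$ for
$c=(a,b,p)$, since $W_{ab}$ is free. The other second derivatives vanish.
Since $E$ maps onto $T$ under $y_1$, we have $R_3\circ F=T$. Part (ii)
follows from Lemma \ref{free}(ii) and Proposition \ref{generic}(iii),(iv),
taking $G_2=0$ in (iii).
\end{proof}

\subsection{Deformations of degree zero}\label{degzero}

Let $P=\bigoplus_cB_c^\perp\subset T^*\otimes R_1$, so that $P\circ F=0$. Our
aim in this section is the following result.

\begin{proposition}\label{zero}
Every $G\in T\otimes\D_3$ with $P\circ G\subset I^\perp$ is trivial.
\end{proposition}

Fix such a $G$. Write $\partial_cG\in(T\otimes Z_c)\otimes\D_2$ for its
gradient in the variables of the block $c$. The space $I^\perp_2$ is spanned
by the coefficients of the gradients $\partial_eF\in B_e\otimes\D_2$. So
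there are linear maps $f_{ce}:B_e\to T\otimes Z_c$ with
\begin{equation}\label{ef}
\partial_cG\equiv\sum_e(f_{ce}\otimes1)\,\partial_eF\pmod{B_c\otimes\D_2}.
\end{equation}
For a column block $b$ and $p\in W_b$, we write $f_{cb}(p)$ for the result of
applying $f_{cb}$ to the columns of $p$. Two tensors are congruent modulo
$B_c$ if their difference satisfies $B_c$.

Suppose that $c\ne a$ and that $c$ is not a private block of $(a,b)$. For a
basis element $p$ of $W_{ab}$, let
$G^c_{ab}(p)\in T\otimes Y\otimes U\otimes Z_c$ be the component of $G$ in the
blocks $(a,b,p)$, $a$, $c$. We extend this linearly to $p\in W_{ab}$. Products
of variables of $(a,b,p)$ and $a$ occur in $\partial_eF$ only for $e=b$. So
\eqref{ef} gives
\begin{equation}\label{eG}
G^c_{ab}(p)\equiv f_{cb}(p)\pmod{B_c}.
\end{equation}
The right side does not depend on $a$, and this lets us compare different
summands of $F$.

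\begin{lemma}\label{off}
Let $b$ be a column block, $c\ne b$ any block, and $\sigma$ a face. For
$p\in\sigma\cap W_b$ we have $f_{cb}(p)\in\Hom(U',Z_c)\sigma$ modulo $B_c$.
\end{lemma}
\begin{proof}
By Lemma \ref{local}(v) there are two principal indices $i_1,i_2\in J$ for
which $\Sigma_{i_1}\oplus\Sigma_{i_2}$ meets $\sigma+\Sigma_c$ in zero. We
choose them different from the index of $c$ or, if $c$ is private, from the
index of its row block. Let $a_k=(\sigma,i_k)$ and $G_k=G^c_{a_kb}(p)$.

No summand of $F$ involves both $c$ and a private block of $(a_k,b)$. So
$G_k$ satisfies $B_{a_k}$, by \eqref{ef}. In the same way $G_k$ satisfies $E$
at $Y$: modulo $M(W_{a_kc})$ if $c$ is a column block, and exactly otherwise.
By \eqref{eG}, $G_1-G_2$ satisfies $B_c$.

If $c$ is not a column block, Proposition \ref{generic}(iii) gives
$G_k\in\Hom(U',Z_c)\Sigma$. If it is, Proposition \ref{generic}(ii) and Lemma
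\ref{local}(ii) give $G_k\in\End(U')\Sigma+\End(Y)W_{a_kc}$. The last summand
satisfies $B_{a_k}$ and $B_c$, so we may remove it. In both cases Lemma
\ref{local}(i),(iv) now shows that
$G_k\in\Hom(U',Z_c)(\sigma+\Sigma_{i_k})$, and that $G_1-G_2$ is zero or in
$\Sigma_c$. Since $\Sigma$ is free, we can compare these in
$\Hom(U',Z_c)\otimes\Sigma$. The choice of $i_1,i_2$ forces
$G_1\in\Hom(U',Z_c)\sigma$, and \eqref{eG} completes the proof.
\end{proof}

\begin{lemma}\label{diag}
There is a linear map $D:X\to\widehat X$ such that, for every row or column
block $b$ and every $p\in\Pi\cap W_b$, we have $f_{bb}(p)\in Dp+\g p$ modulo
$B_b$.
\end{lemma}
\begin{proof}
Write $G_{ab}=G^b_{ab}$. By \eqref{ef}, $G_{ab}(p)$ lies in
$X+T\otimes Y\otimes M(W_{ab})\subset X^+$. It is congruent to $f_{aa}(p)$
modulo $B_a$, and to $f_{bb}(p)$ modulo $B_b$. Let $a,a'$ be row blocks and
$b,b'$ column blocks, with four different indices, whose spaces $W$ all
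contain $p$. Going around the rectangle
\begin{equation*}
G_{ab}(p),\quad G_{ab'}(p),\quad G_{a'b'}(p),\quad G_{a'b}(p)
\end{equation*}
gives four differences with sum zero, satisfying $B_a,B_{b'},B_{a'},B_b$. By
Proposition \ref{generic}(ii) and Lemma \ref{local}(i), they lie respectively
in
\begin{equation}\label{erect}
\g\Sigma_a,\quad\g\Sigma_{b'},\quad\g\Sigma_{a'},\quad\g\Sigma_b .
\end{equation}
We compare such elements in $\g\otimes\Sigma$, using Proposition
\ref{generic}(i).

We first attach a vector $\delta(p)$ to each $p\in\Pi$. Consider the blocks
$a_i=(\langle p\rangle,i)$ and $b_j=(\langle p\rangle,j)$, and one small
$\Sigma$ containing $p$. After discarding a single index $l$, the remaining
$\Sigma_j$ and $\langle p\rangle$ are independent. By \eqref{erect}, all
$G_{a_ib_j}(p)$ with $i,j\ne l$ agree modulo $\g p$. Let $\delta(p)$ be one
of them.

Let $b$ be any column block with $p\in W_b$. By Lemma \ref{local}(v), choose
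principal indices $i\ne i'$ in $J$ and $j$ in $J'$, different from $l$ and
from the index of $b$, such that $\Sigma_i\oplus\Sigma_{i'}\oplus\Sigma_j$
meets $\Sigma_b$ in zero. Since $p\in\Sigma_b$, applying \eqref{erect} to
$a_i,a_{i'},b,b_j$ gives $G_{a_ib}(p)\in\delta(p)+\g p$. Thus, for column
blocks and likewise for row blocks,
\begin{equation}\label{edelta}
f_{bb}(p)\in\delta(p)+\g p\pmod{B_b}.
\end{equation}

Next let $p,q$ and $\alpha p+\beta q$ be pairwise independent elements of
$\Pi$, spanning the face $\sigma$. We claim that
\begin{equation}\label{eline}
\Delta:=\delta(\alpha p+\beta q)-\alpha\delta(p)-\beta\delta(q)\in\g\sigma .
\end{equation}
Choose row blocks $a_k=(\sigma,i_k)$, $k=1,2$, with
$\sigma,\Sigma_{i_1},\Sigma_{i_2}$ independent. As $f_{a_ka_k}$ is linear,
\eqref{edelta} gives $\Delta=e_k+\gamma_k$, where $e_k\in X^+$ satisfies
$B_{a_k}$ and $\gamma_k\in\End(U)\sigma$. The columns of $\gamma_1-\gamma_2$
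lie in $\col\Sigma$. So Proposition \ref{generic}(ii) applies to
$e_1,-e_2,\gamma_1-\gamma_2,0$. Hence $\Delta\in\g(\sigma+\Sigma_{i_k})$ for
both $k$, which proves \eqref{eline}.

We now define $D$ on the basis $d_0,\ldots,d_{N-1}$ of $X$. By \eqref{eline},
\begin{equation*}
\delta(d_0+d_i)-\delta(d_0)-\delta(d_i)=g_id_0+g'_id_i,\qquad g_i,g_i'\in\g .
\end{equation*}
Set $Dd_0=\delta(d_0)$ and $Dd_i=\delta(d_i)+(g'_i-g_i)d_i$ for
$1\le i<N$. Call $p\in\Pi$ \emph{fixed} if $\delta(p)\in Dp+\g p$. Then
$d_0$, $d_i$ and $d_i+d_0$ are fixed for $1\le i<N$.

If $p\in\Pi$ lies in two different planes $\sigma,\sigma'$, each spanned by
two fixed elements, then $\delta(p)-Dp\in\g\sigma\cap\g\sigma'=\g p$ by
\eqref{eline}, so $p$ is fixed. (In each use of this below, $p$ is
proportional to none of the four elements.) Suppose that $x,y,d_0$ are
independent, and that $x,y,x+d_0,y+d_0$ are fixed. We have
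\begin{align*}
x+y+d_0&\in\langle x+d_0,y\rangle\cap\langle x,y+d_0\rangle,\\
x+y&\in\langle x,y\rangle\cap\langle x+y+d_0,d_0\rangle,\\
x-y&\in\langle x,y\rangle\cap\langle x+d_0,y+d_0\rangle,\\
x-y+d_0&\in\langle x+d_0,y\rangle\cap\langle x-y,d_0\rangle .
\end{align*}
So if $x\pm y\in\Pi_1$, then $x\pm y$ and $x\pm y+d_0$ are fixed. In
particular $w=d_{N-2}+d_{N-1}$ and $d_N=w+d_0$ are fixed, and so is
\begin{equation*}
d_N+d_0\in\langle d_{N-2}+d_0,d_{N-1}+d_0\rangle\cap\langle w,d_0\rangle .
\end{equation*}
By Lemma \ref{Pi}(ii) every element of $\Pi$ is fixed. With \eqref{edelta},
this completes the proof.
\end{proof}

\begin{lemma}\label{tie}
Let $b=(\sigma_b,j)$ be a column block and $c$ any block. Put $f=f_{cb}$ if
$c\ne b$, and $f=f_{bb}-D$ if $c=b$. There is $\lambda\in\Hom(U',Z_c)$ with
$f(p)\equiv\lambda p$ modulo $B_c$ for all $p\in\sigma_b+W_j$.
\end{lemma}
\begin{proof}
By Lemmas \ref{off} and \ref{diag}, for each $p\in\Pi\cap W_b$ we have
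$f(p)\equiv\lambda_pp$ with $\lambda_p\in\Hom(U',Z_c)$; for $c=b$ note that
$\h'p$ satisfies $B_b$. The space $\sigma_b+W_j$ is spanned by the set $S$
consisting of $\Pi\cap\sigma_b$ and the $q_{jk}$. Suppose that $p,z$ are
independent and that $p$, $z$ and $w=p\pm z$ lie in $\Pi\cap W_b$. Then
\begin{equation}\label{etie}
(\lambda_w-\lambda_p)p\pm(\lambda_w-\lambda_z)z
\end{equation}
satisfies $B_c$. By Lemma \ref{local}(iv), $\lambda_p=\lambda_z$ if $c$ is
not a column block. Such pairs connect $S$, by Lemma \ref{Pi}(iii), so that
case is done.

Let $c$ be a column block. Now \eqref{etie} lies in $\Sigma_c$. So
$\lambda_p-\lambda_z$ is a scalar, which is zero when $p,z$ are independent
modulo $W_c$. Subtracting one $\lambda$ from $f$, we may assume that
$\lambda_p$ is a scalar for all $p\in S$. Its value matters only when
$p\notin W_c$.

{\bf Case 1: the index of $c$ is not $j$.} By \eqref{eSa},
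$\dim(\Sigma_j\cap\Sigma_c)\le2$. So any four of $q_{j1},\ldots,q_{j5}$ span
at least two dimensions modulo $W_c$. By Lemma \ref{Pi}(iii), each
$p\in S\setminus W_c$ has $\lambda_p=\lambda_z$ for one of these five vectors
$z\notin W_c$. Two such vectors $z$ are independent modulo $W_c$, or else
each is independent of a third. Their pairwise sums are in $\Pi$. So all the
relevant scalars agree.

{\bf Case 2: the index of $c$ is $j$.} Now $f\equiv0$ on $W_j$, and
$f(\sigma_b)\subset\sigma_b$ modulo $B_c$. If $c=b$ we are done. Otherwise,
let $p\in\sigma_b\cap W_c$, and let $f(p)\equiv x\in\sigma_b$. By
\eqref{eSa}, $p=p'+w$ with $p'\in\sigma_c$ and $w\in W_j$. Lemma \ref{off}
shows that $x\equiv f(p')$ is congruent to an element of
$\End(U')\sigma_c$. By Lemma \ref{local}(iv) this forces $x\in\Sigma_c$. So
$f$ induces an endomorphism of $\sigma_b/(\sigma_b\cap W_c)$. If this space
has dimension two, then three elements of $\Pi\cap\sigma_b$ give three
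distinct eigenlines. So the endomorphism is always a scalar, and this scalar
serves as $\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}]
Lemma \ref{tie} and its mirror image, applied to the blocks $(0,j)$, show
that $D$ is compatible with every $B_j$. By Lemma \ref{WB}(iii), $D$ is the
restriction of an element of $g+\g$ with $g\in\End T$. Let $b$ be a column
block. The columns of $\sigma_b+W_j$ span $B_b$. So, modulo $B_c$, the map
$f_{cb}$ is induced by a linear map $\lambda_{cb}:Z_b\to Z_c$, with $g$ added
when $c=b$. The same holds for row blocks.

Subtract from $G$ the element $gF$, and the image of $F$ under the derivation
of $\D$ given by the $\lambda_{cb}$. Both are trivial. Now only private
blocks $e$ occur in \eqref{ef}, that is,
\begin{equation}\label{erest}
P\circ G\subset\bigoplus_{a,b}M(W_{ab}),\qquad M(W_{ab})\subset Z_aZ_b .
\end{equation}
This is a separate condition on the component of $G$ in each triple of
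blocks. If a block is repeated we polarize, and regard the component as a
tensor. When the triple does not contain both a row block and a column
block, the component is a solution, and is zero by Lemma \ref{shape}(ii).

Consider then a triple $a,b,c$ with $a$ a row block and $b$ a column block.
The elements of $\Hom(Y,Z_c)W_{ab}$ are trivial: they arise from $F$ by
substituting variables of $c$ for the private variables of $(a,b)$, and each
of the latter occurs in only one summand of \eqref{eF}. If $c$ is private,
the component lies in this space by Lemma \ref{local}(iii).

Otherwise we may assume that $c$ is a row block, of index $l$. By Proposition
\ref{generic}(v) the component is $G'+G''$, with $G'\in\Hom(Y,Z_c)\Sigma$
and $G''\in\Hom(Y,Z_a)\Sigma$. As $G''$ satisfies $C_l$ at $Z_c$,
\eqref{erest} shows that $G'$ satisfies $C_l$ modulo $M(W_{ab})$. Write
$G'=\sum\mu_kp_k$, using a basis of $\Sigma$ that extends one of $W_{ab}$. By
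freeness, each term with $p_k\notin W_{ab}$ satisfies $C_l$ exactly, so is
zero by Proposition \ref{generic}(iv). Thus $G'$ is trivial, and so is $G''$
by symmetry. This completes the proof of the Proposition.
\end{proof}

\subsection{The remaining degrees}\label{end}

\begin{theorem}\label{main}
The algebra $A$ of Definition \ref{defF} is defined over $\Q$, and is level
of socle degree three and type $t$. It satisfies $T^1(A)=0$.
\end{theorem}
\begin{proof}
The inverse system is generated by rational cubics, and $R_3\circ F=T$. This
gives the first assertion. By Lemma \ref{dual}, it remains to show that every
$G\in T\otimes\D_n$, $n\ge1$, with $P\circ G\subset I^\perp$ is trivial; a
constant $G$ gives $\varphi=0$.

{\bf Case $n\le2$.} We have $T\otimes\D_1=\V\cdot(R_3\circ F)$. Every $B_c$
contains $E$ or some $B_j$. So Lemmas \ref{free}(iii) and \ref{shape}(i) give
$T\otimes\D_2=\V\cdot(R_2\circ F)$.

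{\bf Case $n=3$.} This is Proposition \ref{zero}.

{\bf Case $n\ge4$.} First suppose that $P\circ G=0$. Then $P$ kills all cubic
derivatives of $G$. By Lemma \ref{shape}(ii), each monomial of such a
derivative has one variable of each kind. But a monomial of degree at least
four has a cubic divisor with two variables of one kind. Hence $G=0$. This
settles $n\ge5$, since $I^\perp$ is zero in degrees above three.

When $n=4$ we have $\xi\circ G=\psi(\xi)(F)$ for a linear map
$\psi:P\to T^*$. Fix a block $c$. Choose $a,b$ with $W_{ab}\ne0$, such that
$c$ is not $a$, $b$, or a private block of $(a,b)$. Let $p_1,p_2,\ldots$ be
the chosen basis of $W_{ab}$, and consider the component of $G$ in the blocks
$c$, $(a,b,p_1)$, $a$, $b$. Deleting any one of the last three leaves a
triple that does not occur in $F$. So the component satisfies $E,B_a,B_b$,
and has the form $\sum x_k\otimes p_k$ with $x_k\in Z_c$. For
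$\xi\in B_c^\perp$ we obtain
\begin{equation*}
\sum_k\xi(x_k)(p_k)=\psi(\xi)(p_1),\qquad \xi(x_k)\in T^* .
\end{equation*}
As $W_{ab}$ is free, $\psi(\xi)=\xi(x_1)$. Let $x\in\V$ be the sum of these
vectors $x_1$ over all blocks $c$. Then $P\circ(G-xF)=0$, so $G=xF$, which is
trivial. This completes the proof of the Theorem.
\end{proof}

\begin{corollary}\label{hilb}{\sc Components without moduli.}
\begin{enumerate}[i.]
\item Over every field of characteristic zero, or of large enough
characteristic, there are rigid standard graded Artinian algebras of socle
degree $3m$, for every $m\ge1$.
\item Let $d=\dim A$ and $r\ge\dim\V$. The subschemes of $\mathbb A^r_K$
isomorphic to $\Spec A$ form a smooth irreducible open subset of
$\Hilb^d(\mathbb A^r_K)$, of dimension $rd-\dim\Der_K(A)$. Its closure is an
elementary component.
\end{enumerate}
\end{corollary}
\begin{proof}
The formation of $T^1$ commutes with field extension. The algebra $A$, a
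presentation of $I$, and the finite exact complex expressing $T^1(A)=0$
spread out over some ring $\mathbb Z[1/n]$. So $A$ has rigid reductions in
all large characteristics. The tensor powers are rigid since
$T^1(A\otimes A')=(T^1(A)\otimes A')\oplus(A\otimes T^1(A'))$. This proves
(i).

The generating $r$-tuples of $A$ form a dense open subset of the vector space
$A^r$, which maps to the Hilbert scheme with the stated image. Up to sign,
the differential of this map is $\Der_K(R,A)\to\Hom_R(I,A)$, for the
corresponding presentation. It is onto, with kernel $\Der_K(A)$. So the
Hilbert scheme is smooth along the image, and the map is smooth, hence open.
This proves (ii).
\end{proof}

\begin{remark}{\sc How small can a rigid algebra be?}
In characteristic zero the socle degree cannot be lowered. A local algebra
$A\ne K$ of socle degree at most two is graded, of Hilbert function
$(1,r,h)$. If $r\le3$ it has length at most ten, so is smoothable
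\cite{DJNT}. If $r\ge4$, rigidity requires an open orbit in the Grassmannian
of spaces of quadrics, so $h(\binom{r+1}2-h)\le r^2-1$. Then $h$ or
$\binom{r+1}2-h$ is at most one. Such an algebra is monomial, or has Hilbert
function $(1,r,1)$, or is the limit under dilation of general points on a
quadric cone. All are smoothable (see \cite{CEVV} for the first two).

Our algebra is very large. We have made no attempt to estimate its embedding
dimension, and the least length of a rigid algebra remains unknown. The
construction does not decide whether a rigid Artinian algebra can be
Gorenstein, and it does not cover small characteristics.
\end{remark}

\end{document}
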